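\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\capa{\operatorname{cap}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{la}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\begin{document}
\title{The minimum modulus of entire functions of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the best constant in Littlewood's minimum modulus theorem
for entire functions of order $\rho$ is
$-2\log\rho+2\log\log\log\rho-2\log(4/e)+o(1)$ as $\rho\to\infty$,
and that the corresponding constant for functions of infinite order
is~$-2$. Hayman had shown in 1952 that the latter lies between $-2.19$
and $-0.09$.
\end{abstract}
\maketitle

\section{Introduction and results}
For a nonconstant entire function $f$ put
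$$m(r):=\min_{|z|=r}|f(z)|\quad\text{and}\quad M(r):=\max_{|z|=r}|f(z)|.$$
Littlewood~\cite{Lit} proved in 1908 that
$$C(\rho):=\inf_f\ \limsup_{r\to\infty}\frac{\log m(r)}{\log M(r)}>-\infty,$$
where the infimum is taken over all $f$ of a given finite order $\rho$.
By the theorem of Wiman and Valiron, $C(\rho)=\cos\pi\rho$ for
$0\leq\rho\leq 1$; see~\cite[Chapter~6]{Hay89} for an account of the subject.

For $f(z)=\exp(z^n)$ we have $m(r)=1/M(r)$, and Wiman conjectured that
nothing essentially worse can happen for larger orders.
W.\ K.\ Hayman~\cite{Hay52} disproved this. He showed that
$$-2.19\log\rho\leq C(\rho)\leq -0.09\log\rho$$
for large $\rho$. He also showed that
$$C(\infty):=\inf_f\ \limsup_{r\to\infty}
\frac{\log m(r)}{\log M(r)\,\log\log\log M(r)},$$
with the infimum now taken over all $f$ of infinite order, satisfies
$$-2.19\leq C(\infty)\leq-0.09.$$
Later A.\ Fryntov~\cite{Fry} proved that $C(\rho)<-1$ for every $\rho>1$,
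and D.\ Drasin constructed a function of order $1$ with $m(r)M(r)\to0$.

This leaves the problem of finding $C(\infty)$ and the asymptotic
behavior of $C(\rho)$. To our knowledge Hayman's bounds have not been
improved; see~\cite[Chapter~2]{HL} and the comments on Chapter~V
in~\cite{EL}. We shall find $C(\infty)$, and we shall find $C(\rho)$ up
to an error which tends to $0$. Write $\log_k$ for the $k$-th iterate of
the logarithm and put
$$\Psi(\rho):=2\log\frac{4\rho}{e\log\log\rho}.$$

\begin{thm}\label{thm1}
We have $C(\rho)=-\Psi(\rho)+o(1)$ as $\rho\to\infty$. More precisely,
for each $\varepsilon>0$ there exists $\rho_0$ such that the following
holds for $\rho_0\leq\rho<\infty$.

{\rm (a)} There is an entire function of order and lower order $\rho$
such that
$$\log m(r)\leq-(\Psi(\rho)-\varepsilon)\log M(r)$$
for all large $r$.

{\rm (b)} Every entire function of lower order at most $\rho$ and order
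at least $\rho$ satisfies
$$\log m(r)>-(\Psi(\rho)+\varepsilon)\log M(r)$$
for some arbitrarily large $r$.
\end{thm}

\begin{thm}\label{thm2}
We have $C(\infty)=-2$. More precisely, with $M=M(r)$, the following holds.

{\rm (a)} There is an entire function of infinite order such that
$$\log m(r)\leq-2\left(\log_3M+\log_4M+\log_6M\right)\log M$$
for all large $r$.

{\rm (b)} If $\varepsilon>0$, then every nonconstant entire function satisfies
$$\log m(r)>-2\left(\log_3M+\log_4M+(1+\varepsilon)\log_6M\right)\log M$$
for some arbitrarily large $r$.
\end{thm}

The term $\log_5M$ is indeed absent: it is cancelled by the factor
$\log\log\rho$ in the definition of $\Psi$.

Here is an outline of the argument. Our construction resembles one of
Bergweiler, Drasin and Langley~\cite{BDL}. Using work of
Bala\v{s}ov~\cite{Bal}, they make an entire function small along a
logarithmic spiral by putting its zeros there, and they choose the pitch
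so that the spiral is invariant under a prescribed multiplication. For
our purpose $f$ cannot be small enough on a whole spiral, since by a
theorem of Hayman and Kjellberg~\cite{HK} the set where
$\log|f(z)|<-K\log M(|z|)$ has only bounded components if $K>1$. We
therefore use a discrete spiral, namely the radial slits
$$\omega^k\cdot[1,|\omega|],\quad k\geq0,\qquad\text{where}\quad
\omega:=\exp\frac{\ell+2\pi i}{\rho}.$$
Multiplication by $\omega$ maps each slit onto the next, and every large
circle about $0$ meets one of them.

In \S\ref{construction} we move part of the Riesz mass of $|z|^\rho$ onto
these slits. The model for this operation is the classical inequality
\begin{equation}\label{model}
2\log|(1-w)e^w|\leq|w|^2,
\end{equation}
in which equality holds for $|w-1|=1$. This is where the constant $2$
comes from. The regions from which the mass is taken must be disjoint,
and this determines the pitch: $\ell$ will be about
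$2\rho^{-1}\log\log\rho$.

In \S\ref{local} we show that an arbitrary entire function cannot have
essentially larger clusters of zeros than the model~(\ref{model}), and
that clusters of nearly maximal size keep the same distance from each
other as in our example. In \S\ref{counting} we count these clusters, and
in \S\ref{global} we deduce part (b) of both theorems.

Throughout, we write
$$\Lambda:=\log\rho\quad\text{and}\quad\lambda:=\log\log\rho .$$
Unless something else is said, $O$ and $o$ refer to $\rho\to\infty$ and
are uniform in everything except the fixed small parameters $\varepsilon$
and $\delta$. The open disk with center $a$ and radius $s$ is $D(a,s)$.

\section{The construction of the examples}\label{construction}
To treat finite and infinite order together, we prescribe the size of
$\log_2M(e^t)$ by a function $X(t)$ which satisfies
\begin{equation}\label{2a}
X'\geq\rho_0\quad\text{and}\quad 0\leq X''\leq (X')^{3/2},
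\end{equation}
with $\rho_0$ large. Then $(X')^{-1/2}$ has Lipschitz constant $\frac12$.
Hence, if $\rho=X'(t_*)$ and $|t-t_*|\leq\Lambda^2/\rho$, then
$X'(t)/\rho=1+O(\Lambda^2\rho^{-1/2})$. For these $t$ we thus have
\begin{equation}\label{2b}
\begin{aligned}
X'(t)&=\rho\,\bigl(1+O(\rho^{-1/3})\bigr),\\
X(t)&=X(t_*)+\rho(t-t_*)+O(\rho^{-1/3}).
\end{aligned}
\end{equation}

\begin{prop}\label{prop1}
For $0<\varepsilon<1$ there exists $\rho_0$ with the following property.
If $X\in C^2(\R)$ satisfies~$(\ref{2a})$, then there is an entire function
$f$ with $f(0)=1$ such that, for all large $t$,
$$\log M(e^t)\leq 2e^{X(t)},\qquad \log m(e^t)\leq -e^{X(t)}$$
and
$$\log m(e^t)\leq-\bigl(\Psi(X'(t))-\varepsilon\bigr)\log M(e^t).$$
\end{prop}

As in~\cite{Fry}, we first construct a subharmonic function. Put
$\delta:=\varepsilon/7$ and, for large $\rho$,
$$\eta:=\Lambda^{-1-\delta},\quad R:=1-2\eta,\quad
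\ell:=(2+3\delta)\frac{\lambda}{\rho},\quad L:=(2+2\delta)\lambda .$$
We begin with the standard function which moves the area measure of a
disk to its center. Let
$$q(w):=|w|^2-R^2-2R^2\log\frac{|w|}{R}\quad\text{for }|w|\leq R$$
and $q(w):=0$ for $|w|>R$. Then $q\geq0$, and $q$ is $C^1$ away from $0$.
Its distributional Laplacian is $4$ times area measure on $D(0,R)$, minus
a point mass at $0$.

Let $\nu$ be the equilibrium measure of the segment $J:=[1,e^{\ell/2}]$,
whose length satisfies $|J|\sim\ell/2$ and $|J|\leq\eta$. The convolution
$p:=q*\nu$ is continuous and nonnegative, vanishes for $|w-1|\geq1-\eta$,
and satisfies $\Delta p\leq4$. The potential $\int\log|w-w'|\,d\nu(w')$ is
continuous and equals $\log(|J|/4)$ on $J$. By scaling it is
$\log(|J|/4)+o(1)$ if $\dist(w,J)=o(|J|)$. Since
$\eta\log(1/\ell)\to0$, for such $w$ we obtain
$$p(w)\geq -R^2+2R^2\log\frac{4R}{|J|}-o(1)
=2\log\frac{8}{\ell}-1-o(1).$$
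Note that $2\log(8/\ell)\geq\Psi(\rho)+2-3\delta$.

For $z=x+iy$ we put $P_\rho(z):=p(e^{z/2})$ if $|y|<\pi$ and
$P_\rho(z):=0$ otherwise. Since $L=-2\log\eta$, the support of $P_\rho$ is
a compact subset of
$$Q_\rho:=\{x+iy:-L\leq x\leq2,\ |y|<\pi\}.$$
We have $\Delta P_\rho\leq e^x$ and, for large $\rho$,
\begin{equation}\label{2c}
P_\rho(z)\geq\Psi(\rho)+1-4\delta\quad\text{if }\
\dist(z,[0,\ell])\leq\rho^{-2}.
\end{equation}

Next we define the spiral, in the logarithmic coordinate
$\zeta=t+i\theta$. The points $\zeta_k=t_k+i\theta_k$ are given by
$$\zeta_1:=0,\qquad \rho_k:=X'(t_k),\qquad
\zeta_{k+1}:=\zeta_k+\frac{\ell_k+2\pi i}{\rho_k}.$$
Here $\ell_k$, and below $L_k$, are the values of $\ell$ and $L$ for
$\rho=\rho_k$. The sequence $(\rho_k)$ is nondecreasing, so
$(\ell_k/\rho_k)$ and $(L_k/\rho_k)$ are nonincreasing. Also
$t_k\to\infty$, for otherwise the steps $\ell_k/\rho_k$ would be bounded
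below.

We claim that the rectangles
$$Q_{k,n}:=\zeta_k+2\pi in+\rho_k^{-1}Q_{\rho_k},\qquad k\geq1,\ n\in\Z,$$
are pairwise disjoint. This is clear for two rectangles with the same
$k$. Let $j<k$. If $k-j\leq\rho_j-1$, then
$$\frac{2\pi}{\rho_j}\leq\theta_k-\theta_j\leq2\pi-\frac{2\pi}{\rho_j},$$
so $Q_{j,n}$ and $Q_{k,n'}$ have disjoint projections on the imaginary
axis. Otherwise $k\geq j+\lfloor\rho_j\rfloor$. For
$j\leq j'\leq j+\rho_j$ we have $t_{j'}-t_j\leq\ell_j$, and thus
$\rho_{j'}\sim\rho_j$ by~(\ref{2b}). Hence
$$t_k-t_j\geq(1-o(1))\,\ell_j>\frac{L_j+2}{\rho_j}
\geq\frac{L_k}{\rho_k}+\frac{2}{\rho_j},$$
so the projections on the real axis are disjoint. This proves the claim.

We now put
$$U(\zeta):=e^{X(t)}-\sum_{k\geq1}\sum_{n\in\Z}
\bigl(1-\rho_k^{-1/4}\bigr)e^{X(t_k)}
P_{\rho_k}\bigl(\rho_k(\zeta-\zeta_k-2\pi in)\bigr).$$
The sum is locally finite. The term with indices $k,n$ is supported in
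$Q_{k,n}$, and by~(\ref{2b}) its Laplacian there is at most
$$\bigl(1-\rho_k^{-1/4}\bigr)\rho_k^2\,e^{X(t_k)+\rho_k(t-t_k)}
\leq X'(t)^2e^{X(t)}\leq\Delta e^{X(t)}.$$
Thus $U$ is continuous and subharmonic, has period $2\pi i$, and satisfies
$U(\zeta)\leq e^{X(t)}$. For $t_k\leq t\leq t_{k+1}$ it follows
from~(\ref{2b}) and~(\ref{2c}) that
\begin{equation}\label{2d}
U(\zeta')\leq-\bigl(\Psi(X'(t))-5\delta\bigr)e^{X(t)}
\quad\text{if }\ |\zeta'-(t+i\theta_k)|\leq X'(t)^{-3}.
\end{equation}
Setting $u(e^\zeta):=U(\zeta)$ and $u(0):=0$ we obtain a continuous
subharmonic function in $\C$.

To pass to an entire function we need only an estimate from above. It is
provided by a special case of a theorem of H\"ormander and
Bombieri~\cite[Theorem~4.4.4]{Hor}.

\begin{la}\label{lahor}
If $u:\C\to\R$ is continuous and subharmonic, then there is an entire
function $f$ with $f(0)=1$ and
$$\int_\C|f(z)|^2e^{-2u(z)}(1+|z|^2)^{-3}\,dx\,dy<\infty .$$
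\end{la}

With this $f$, we apply the mean value inequality to $|f(e^\zeta)|^2$ on
the disk $D_\zeta:=D(\zeta,X'(t)^{-3})$. As $t\to\infty$ we get
$$\log|f(e^\zeta)|\leq\sup_{D_\zeta}U+3\log X'(t)+2t+O(1).$$
By~(\ref{2a}) we have $(2\sqrt{X'})'\leq X'$, so $X'=O(X^2)$ and $t=O(X)$
as $t\to\infty$. The last three terms are therefore $o(e^X/X')$ as
$t\to\infty$. Moreover, $X\leq X(t)+2X'(t)^{-2}$ on the real projection of
$D_\zeta$. Using $U\leq e^X$ and~(\ref{2d}) we conclude that
$$\log M(e^t)\leq\Bigl(1+\frac1{X'(t)}\Bigr)e^{X(t)}$$
and
$$\log m(e^t)\leq-\bigl(\Psi(X'(t))-6\delta\bigr)e^{X(t)}$$
for large $t$. Since $\Psi(\rho)/\rho<\delta$ for large $\rho$,
Proposition~\ref{prop1} follows.

\begin{proof}[Proof of Theorem~$\ref{thm1}${\rm(a)}]
We may assume that $\varepsilon<1$, and we take $X(t):=\rho t$. Only the
lower bound for the growth remains to be checked. Since $f(0)=1$, Cartan's
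estimate~\cite[Chapter~I, Theorem~11]{Lev} gives for each $r>0$ some
$r'\in[r,2r]$ with $\log m(r')\geq-H\log M(4er)$, where $H$ is an absolute
constant. Hence $\log M(4er)\geq r^\rho/H$ for large $r$. As
$\log M(r)\leq2r^\rho$, the order and the lower order are equal to $\rho$.
\end{proof}

For $\beta\geq0$ and large $x$ we put
$$h_\beta(x):=x\,\log x\,\log_2x\,(\log_3x)^{1+\beta}.$$
Then $0\leq h_\beta'\leq\sqrt{h_\beta}$ for large $x$, and
$\int^\infty dx/h_\beta(x)$ diverges exactly when $\beta=0$. Since
$\log_3h_\beta(x)=\log_3x+o(1)$ as $x\to\infty$, we have
\begin{equation}\label{2e}
\Psi(h_\beta(x))=2\bigl(\log x+\log_2x+(1+\beta)\log_4x\bigr)
+2\log\frac4e+o(1).
\end{equation}

\begin{proof}[Proof of Theorem~$\ref{thm2}${\rm(a)}]
Let $\rho_0$ correspond to $\varepsilon=\frac12$. Choose a smooth
nondecreasing function $h:\R\to[\rho_0,\infty)$ with $h'\leq\sqrt h$ which
agrees with $h_0$ for large $x$. The solution of $X'=h(X)$, $X(0)=0$,
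exists on all of $\R$ and satisfies~(\ref{2a}). The function given by
Proposition~\ref{prop1} is nonconstant and satisfies
$\log_2M(e^t)\leq X(t)+1$ for large $t$. Since $2\log(4/e)>\frac12$, the
required inequality follows from~(\ref{2e}). The order is infinite by
Littlewood's theorem.
\end{proof}

\section{Clusters of zeros}\label{local}
The lower bounds come from a local statement, which we formulate in
rescaled logarithmic coordinates.

\begin{prop}\label{prop2}
For $0<\varepsilon\leq1$ there exists $\rho_0$ such that the following
holds for $\rho\geq\rho_0$. Let $v=c\log|F|$, where $c>0$ and $F$ is an
entire function of period $2\pi i\rho$. Put
$$A(x):=\min_{y\in\R}v(x+iy)\quad\text{and}\quad
B(x):=\max_{y\in\R}v(x+iy).$$
Suppose that $B(0)\geq1-1/\Lambda$ and that, for $|x|\leq\Lambda^2$,
\begin{equation}\label{3a}
0\leq B(x)\leq e^x\quad\text{and}\quad
\frac1{2\pi\rho}\int_0^{2\pi\rho}v(x+iy)\,dy\geq-e^x .
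\end{equation}
Then there exists $x\in[-\Lambda,\Lambda]$ such that
$$B(x)\geq e^x/\Lambda\quad\text{and}\quad
A(x)>-(\Psi(\rho)+\varepsilon)B(x).$$
\end{prop}

The proof occupies this section and the next. We put
$$\Theta:=\Psi(\rho)+\varepsilon=2\Lambda+O(\lambda),\qquad
V(z):=e^{-\re z}v(z),$$
and consider the closed set
$$E:=\{x+iy:|x|\leq\Lambda,\ v(x+iy)\leq-\Theta B(x)\}.$$
Let $g(x):=1-e^{-x}B(x)$ for $|x|\leq6\Lambda$, and extend $g$
continuously to $\R$ so that it is constant on each of the two remaining
half-lines. Then $0\leq g\leq1$. Since $B$ is convex, (\ref{3a}) gives
$|B'(x)|\leq e^{x+1}$ for $|x|\leq 6\Lambda$, so $g$ has Lipschitz
constant~$4$. For $|x|\leq6\Lambda$ we also have
\begin{equation}\label{3b}
1-V(x+iy)\geq g(x)\quad\text{and}\quad
\int_0^{2\pi\rho}|v(x+iy)|\,dy\leq6\pi\rho e^x .
\end{equation}

The disk $|w-1|<1$ in~(\ref{model}) corresponds under $w=e^{z/2}$ to
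$$\Omega:=\{x+iy:|y|<\pi,\ x<\sigma(y)\},\qquad
\sigma(y):=2\log\Bigl(2\cos\frac y2\Bigr).$$
The function $\xi(z):=e^{z/2}-1$ maps $\Omega$ conformally onto the unit
disk, and it maps the boundary point
$\gamma(\alpha):=\sigma(\alpha)+i\alpha$ to $e^{i\alpha}$. We shall use
the Green function
$$G(z,\zeta):=\log\left|
\frac{1-\overline{\xi(z)}\xi(\zeta)}{\xi(z)-\xi(\zeta)}\right|$$
and the harmonic function
$$\phi(z):=\frac{1-|\xi(z)|^2}{|1+\xi(z)|^2}=2e^{-x/2}\cos\frac y2-1 .$$
The latter is positive in $\Omega$ and vanishes on $\partial\Omega$, and
$\phi(0)=1$. On $\partial\Omega$ we have
$|\nabla\phi|\,|d\gamma|=2e^{-\sigma(\alpha)}d\alpha$.

The image of the measure $d\alpha/2\pi$ on $(-\pi,\pi)$ under $\sigma$ has
the density
$$k(t):=\frac{e^{t/2}}{\pi\sqrt{4-e^t}}\geq\frac{e^{t/2}}{2\pi}
\quad\text{for }t<\log4,$$
with $k(t):=0$ for $t\geq\log4$. Since
$\sigma(\alpha)=2\log|1+e^{i\alpha}|$, we have $\int t\,k(t)\,dt=0$. We put
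$$g_1(x):=\int_\R g(x+t)k(t)\,dt .$$

Now fix $z_0=x_0+iy_0$ with $|x_0|\leq\Lambda$. Let
$v_0(z):=e^{-x_0}v(z_0+z)$ and let $\mu_0:=\Delta v_0/2\pi$ be its Riesz
measure. Put $s_0:=\Lambda^{-2}$. For $s\in\{s_0,5s_0\}$ we define
$$d_s(z_0):=2-\mu_0(D(0,2s)),$$
and we denote by $\ell_s(z_0)$ the Lebesgue measure of the projection of
$E\cap\overline{D(z_0,s)}$ on the real axis.

Our hypotheses say nothing about the far left part of $\Omega$, so we cut
it off. Let $\chi$ be a smooth function of $x=\re z$ with
$0\leq\chi\leq1$, with $\chi=0$ for $x\leq-4\Lambda-1$ and $\chi=1$ for
$x\geq-4\Lambda$, and with $\chi',\chi''=O(1)$. We define the nonnegative
quantities
\begin{align*}
I_1(z_0)&:=\int_{\Omega\setminus D(0,2s)}\chi\phi\,d\mu_0,\\
I_2(z_0)&:=\frac1\pi\int_{-\pi}^{\pi}\chi(\gamma(\alpha))
\bigl(1-V(z_0+\gamma(\alpha))\bigr)\,d\alpha .
\end{align*}

\begin{la}\label{lagreen}
We have
\begin{equation}\label{3c}
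d_s(z_0)=I_1(z_0)+I_2(z_0)+O(s)\geq2g_1(x_0)-O(s).
\end{equation}
Moreover, uniformly for $z$ in any fixed compact subset of $\Omega$,
\begin{equation}\label{3d}
v_0(z)=2+2\re\xi(z)-\int_\Omega\chi(\zeta)G(z,\zeta)\,d\mu_0(\zeta)
+O\bigl(I_2(z_0)+\rho^{-1}\bigr).
\end{equation}
\end{la}

\begin{proof}
These are truncated forms of the formulas of Carleman and of Poisson and
Jensen. We apply Green's formula in $\Omega$ to $v_0$ and $\chi\varphi$,
where $\varphi=\phi$ or $\varphi=G(z,\cdot)$. The cutoff produces the area
integral of $v_0\,(2\chi'\varphi_x+\chi''\varphi)$ over the part of
$\Omega$ where $-4\Lambda-1\leq x\leq-4\Lambda$. On that set $\varphi$ and
$\varphi_x$ are $O(\rho^2)$, while the integral of $|v_0|$ is
$O(\rho^{-3})$ by~(\ref{3b}). So this term is $O(\rho^{-1})$. We also note
that $\chi(\gamma(\alpha))=1$ outside a set of $\alpha$ of measure
$O(\rho^{-2})$, and that
$v_0(\gamma(\alpha))=e^{\sigma(\alpha)}V(z_0+\gamma(\alpha))$.

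For $\varphi=\phi$ we obtain
\begin{align*}
\int_\Omega\chi\phi\,d\mu_0
&=\frac1\pi\int_{-\pi}^\pi\chi(\gamma(\alpha))V(z_0+\gamma(\alpha))\,d\alpha
+O(\rho^{-1})\\
&=2-I_2(z_0)+O(\rho^{-1}).
\end{align*}
Since $\phi=1+O(s)$ in $D(0,2s)$, this shows first that
$\mu_0(D(0,2s))=O(1)$ and then that the equality in~(\ref{3c}) holds. The
inequality follows since $I_2(z_0)\geq2g_1(x_0)-O(\rho^{-2})$
by~(\ref{3b}).

For $\varphi=G(z,\cdot)$ the boundary term is the Poisson integral, at the
point $\xi(z)$, of
$\chi(\gamma(\alpha))e^{\sigma(\alpha)}V(z_0+\gamma(\alpha))$. It differs
by $O(I_2(z_0)+\rho^{-2})$ from the Poisson integral of
$e^{\sigma(\alpha)}=2+2\cos\alpha$, which is $2+2\re\xi(z)$. This
gives~(\ref{3d}).
\end{proof}

To estimate the size of $E$ we use two classical facts about logarithmic
capacity, due to P\'olya and Frostman; see~\cite[Theorems 3.3.4, 5.3.1
and 5.3.2]{Ran}.

\begin{la}\label{lacap}
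Let $K\subset\C$ be a compact set whose projection on $\R$ has measure
$\ell>0$. Then $\capa K\geq\ell/4$, and the equilibrium measure $\nu$ of
$K$ satisfies $\int\log|z-\zeta|\,d\nu(z)\geq\log\capa K$ for all
$\zeta\in\C$.
\end{la}

\begin{la}\label{lasize}
Write $d=d_s(z_0)$. If $\ell_s(z_0)>0$, then
\begin{equation}\label{3e}
(2-d)\log\frac{8}{\ell_s(z_0)}\geq\Theta\,(1-g(x_0))+2
-O\bigl(\lambda|d|+\Lambda^{-1}\bigr).
\end{equation}
In particular,
\begin{equation}\label{3f}
d_s(z_0)\leq2g(x_0)+O(\lambda/\Lambda)\quad\text{if }\
\ell_s(z_0)\geq\rho^{-1}\Lambda^{-5}.
\end{equation}
\end{la}

\begin{proof}
Let $|z|\leq s$. Since $\xi(0)=0$ and $\xi'(0)=\frac12$, we have
$$G(z,\zeta)=\log\frac{2}{|z-\zeta|}+O(s)\quad\text{for }\zeta\in D(0,2s).$$
For the other $\zeta\in\Omega$ we have $G(z,\zeta)=O(\lambda\phi(\zeta))$.
Indeed, if $|\xi(\zeta)|\leq\frac12$, then $G(z,\zeta)=O(\log(1/s))$ and
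$\phi(\zeta)\geq\frac13$. If $|\xi(\zeta)|>\frac12$, then
$G(z,\zeta)=O(1-|\xi(\zeta)|^2)=O(\phi(\zeta))$. Thus~(\ref{3c})
and~(\ref{3d}) give
$$v_0(z)\geq2+\int_{D(0,2s)}\log\frac{|z-\zeta|}{2}\,d\mu_0(\zeta)
-O\bigl(\lambda(|d|+s)\bigr).$$
If in addition $z_0+z\in E$, then the Lipschitz continuity of $g$ yields
$$v_0(z)\leq-\Theta\,(1-g(x_0))+O(\Lambda s).$$
We combine these inequalities and integrate with respect to the
equilibrium measure of $\{z:|z|\leq s,\ z_0+z\in E\}$. By
Lemma~\ref{lacap} we obtain~(\ref{3e}).

Under the hypothesis of~(\ref{3f}) we have
$\log(8/\ell_s(z_0))\leq\Lambda+O(\lambda)$. Since $0\leq2-d=O(1)$, we
deduce that $(2-d)\Lambda\geq2\Lambda(1-g(x_0))-O(\lambda)$, as claimed.
\end{proof}

We call $z_0$ \emph{heavy} if $|x_0|\leq\Lambda$ and
$d_{s_0}(z_0)\leq\lambda^9/\Lambda$. The next lemma says that a heavy
point needs about as much room as one of the rectangles $Q_\rho$
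of~\S\ref{construction}.

\begin{la}\label{lasep}
Let $0<\delta<\frac12$ and let $\rho$ be sufficiently large. If $z=x+iy$
and $z'=x'+iy'$ are heavy and $|z-z'|>4s_0$, then
$$|x-x'|\geq2(1-\delta)\lambda\quad\text{or}\quad|y-y'|\geq2\pi(1-\delta).$$
\end{la}

\begin{proof}
Suppose not. By symmetry we may assume that $z'-z=-h+i\beta$ with
$0\leq h<2(1-\delta)\lambda$ and $0\leq\beta<2\pi(1-\delta)$. We take
$s=s_0$ and show that
\begin{equation}\label{3g}
I_1(z)+I_2(z)\geq c_0e^{-h/2}
\end{equation}
for some $c_0>0$ depending only on $\delta$. This is a contradiction,
since $e^{-h/2}\geq\Lambda^{\delta-1}$, while the left side is
$O(\lambda^9/\Lambda)$ by~(\ref{3c}).

Suppose first that $\beta\leq\pi/2$. In the disk $D(z'-z,2s_0)$ we have
$$\phi\geq e^{h/2}\bigl(\sqrt2-1-o(1)\bigr)\geq\tfrac13e^{h/2}$$
and $\chi=1$. In particular this disk lies in $\Omega$. It is disjoint
from $D(0,2s_0)$. As $z'$ is heavy, the measure $\mu_0$ associated with
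$z_0=z$ gives it mass at least $e^{-h}$. Hence
$I_1(z)\geq\frac13e^{-h/2}$.

Suppose now that $\beta>\pi/2$. Choose $b>0$ with
$-b<\sigma(\pi(1-\delta))$. Then
$$K:=\{t+i\theta:-b-1\leq t\leq-b,\ |\theta|\leq\pi(1-\delta)\}$$
is a compact subset of $\Omega\setminus\{0\}$. We apply~(\ref{3d}) with
$z_0=z'$, keeping only the mass in $D(0,2s_0)$. This mass is $2+o(1)$, and
$I_2(z')=o(1)$. For $\zeta\in K$ and $\xi=\xi(\zeta)$ we find that
$$e^{\re\zeta}\,V(z'+\zeta)\leq2+2\re\xi+2\log|\xi|+o(1).$$
Since $e^{\re\zeta}=|1+\xi|^2$, this means that
$$e^{\re\zeta}\bigl(1-V(z'+\zeta)\bigr)\geq|\xi|^2-1-2\log|\xi|-o(1).$$
Therefore $1-V\geq c_1$ on $z'+K$, where $c_1>0$ depends only on $\delta$.

Consider those $\alpha\in(0,\pi)$ for which
$-b-1\leq\sigma(\alpha)+h\leq-b$. They satisfy $\alpha>\pi(1-\delta)$ and
thus $-\pi(1-\delta)<\alpha-\beta<\pi/2$. Hence
$z+\gamma(\alpha)\in z'+K$, and also $\chi(\gamma(\alpha))=1$. The set of
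these $\alpha$ has measure
$$\pi\int_{-b-1-h}^{-b-h}k(t)\,dt\geq\tfrac12e^{-(b+1)/2}e^{-h/2}.$$
So~(\ref{3g}) follows from the definition of $I_2(z)$.
\end{proof}

\section{Counting the clusters}\label{counting}
We now prove Proposition~\ref{prop2}. Suppose that its conclusion fails.
Then
\begin{equation}\label{4a}
x\in\re E\quad\text{whenever}\quad|x|\leq\Lambda\ \text{ and }\
1-g(x)\geq1/\Lambda .
\end{equation}
Our first aim is to show that $B(x)$ is then close to $e^x$ on a long
interval. Put
$$a(x):=\Lambda\,(g(x)-g_1(x)).$$
We claim that
\begin{equation}\label{4b}
a(x)\geq-O(\lambda)\quad\text{for }|x|\leq\Lambda-1 .
\end{equation}
If $1-g(x)\leq2/\Lambda$, then $a(x)\geq-2$. Otherwise~(\ref{4a}) shows
that the interval $[x-s_0/2,x+s_0/2]$ lies in $\re E$. One period of the
vertical strip over this interval is covered by $O(\rho/s_0)$ disks of
radius $s_0$ whose centers have real part $x$. For one of these centers
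$z_0$, the number $\ell_{s_0}(z_0)$ is at least a constant multiple of
$s_0^2/\rho$, and hence at least $\rho^{-1}\Lambda^{-5}$. Now~(\ref{3c})
and~(\ref{3f}) give $g_1(x)\leq g(x)+O(\lambda/\Lambda)$, which
is~(\ref{4b}).

To make use of~(\ref{4b}) we write $g_1-g$ as a second derivative. Let
$$\kappa(t):=\frac12\int_\R\bigl(|t-t'|-|t|\bigr)k(t')\,dt' .$$
Then $\kappa''$ is $k$ minus the unit mass at $0$. Since $k$ has mean $0$,
we have $\kappa(t)=\int(t-t')^+k(t')\,dt'$ for $t\leq0$ and
$\kappa(t)=\int(t'-t)^+k(t')\,dt'$ for $t\geq0$. So $\kappa$ is
continuous, is positive for $t<\log4$, vanishes for $t\geq\log4$, and is
$O(e^{t/2})$ as $t\to-\infty$. In particular, $\kappa$ is at most a
constant multiple of $k$. The function
$$g_2(x):=\int_\R g(x+t)\kappa(t)\,dt$$
is therefore of class $C^2$ and satisfies
$$0\leq g_2=O(g_1)\quad\text{and}\quad g_2''=g_1-g=-a/\Lambda .$$
By hypothesis $g(0)\leq1/\Lambda$, so~(\ref{4b}) gives
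$g_1(0)=O(\lambda/\Lambda)$ and thus $g_2(0)=O(\lambda/\Lambda)$. By
Taylor's formula and~(\ref{4b}),
$$0\leq g_2(x)\leq g_2(0)+g_2'(0)x+O(x^2\lambda/\Lambda)
\quad\text{for }|x|\leq\Lambda-1.$$
Taking $x=\pm1$ we see that $g_2'(0)=O(\lambda/\Lambda)$. Hence
$g_2(x)=O((1+x^2)\lambda/\Lambda)$ in this range.

Put $T:=\lambda^2$. As $\kappa$ has a positive lower bound on $[-1,1]$, we
conclude that
\begin{equation}\label{4c}
\int_{-T}^Tg(x)\,dx=O(T^3\lambda/\Lambda)=O(\lambda^7/\Lambda).
\end{equation}
We shall average with the weight $W(x):=\bigl((1-|x|/T)^+\bigr)^2$, which
has integral $2T/3$ and Lipschitz constant $2/T$. Two integrations by
parts give
\begin{equation}\label{4d}
\int_\R aW\,dx=\frac{4\Lambda}{T}g_2(0)
-\frac{2\Lambda}{T^2}\int_{-T}^Tg_2\,dx\leq O(1).
\end{equation}

Next we show that most of $[-T,T]$ is covered by the projections of the
parts of $E$ near heavy points. Let
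$$S:=\{x\in[-T,T]:g(x)\leq\lambda^8/\Lambda\}.$$
By~(\ref{4c}) the set $[-T,T]\setminus S$ has measure $O(1/\lambda)$, and
$S\subset\re E$ by~(\ref{4a}). We work on the cylinder
$\C/2\pi i\rho\Z$ and cover the set $\{z\in E:\re z\in S\}$ by
$O(\rho T/s_0^2)$ disks of radius $s_0$ with centers in this set. We
discard the disks whose center $z_0$ satisfies
$\ell_{s_0}(z_0)<\rho^{-1}\Lambda^{-5}$. The parts of $E$ in these disks
project to a set of measure $O(T/\Lambda)$. By~(\ref{3f}), the remaining
centers are heavy.

Among them we choose a maximal family $z_j=x_j+iy_j$, $1\leq j\leq N$,
with mutual distances greater than $4s_0$. The closed disks of radius
$5s_0$ about the $z_j$ cover all the disks that were not discarded. Let
$S_j$ be the projection of $E\cap\overline{D(z_j,5s_0)}$ on $\R$, and put
$S':=[-T,T]\cap\bigcup_jS_j$. Then $[-T,T]\setminus S'$ has measure
$O(1/\lambda)$. By~(\ref{4b}) and~(\ref{4d}) we have
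$\int_{S'}aW\,dx\leq O(1)$, and hence
\begin{equation}\label{4e}
\int_{S'}e^{-a}W\,dx\geq\int_{S'}(1-a)W\,dx\geq\frac{2T}{3}-O(1).
\end{equation}

We now estimate the same integral from above. Write $d:=d_{5s_0}(z_j)$.
Then
$$2g_1(x_j)-O(s_0)\leq d\leq d_{s_0}(z_j)\leq\lambda^9/\Lambda,$$
and $g(x_j)\leq\lambda^8/\Lambda$. If $|S_j|>0$, we divide~(\ref{3e}) by
$2-d$ and use $\Theta=2\Lambda+O(\lambda)$ to obtain
\begin{align*}
\log\frac{8}{|S_j|}
&\geq\frac\Theta2+1+\Lambda\Bigl(\frac d2-g(x_j)\Bigr)-o(1)\\
&\geq\frac\Theta2+1-a(x_j)-o(1).
\end{align*}
The definition of $\Psi$ gives
$8e^{-\Theta/2-1}=2\lambda\rho^{-1}e^{-\varepsilon/2}$. Also, $a$ varies
by $O(\Lambda s_0)=o(1)$ on $S_j$. Thus
\begin{equation}\label{4f}
\int_{S_j}e^{-a}\,dx\leq(1+o(1))\,\frac{2\lambda}{\rho}\,e^{-\varepsilon/2}.
\end{equation}

Choose $0<\delta<\frac12$ such that $e^{-\varepsilon/2}<(1-\delta)^2$. Let
$J_j$ be the open interval of length $2(1-\delta)\lambda$ centered at
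$x_j$. If two of these intervals meet, then by Lemma~\ref{lasep} the
corresponding $y_j$ differ by at least $2\pi(1-\delta)$ modulo $2\pi\rho$.
Thus no point lies in more than $\rho/(1-\delta)$ of the $J_j$. It follows
that $N=O(\rho T/\lambda)$ and that
\begin{align*}
\sum_{j=1}^N\max_{S_j}W
&\leq\frac{1}{2(1-\delta)\lambda}\sum_{j=1}^N\int_{J_j}W\,dx
+O\Bigl(\frac{N\lambda}{T}\Bigr)\\
&\leq\frac{\rho}{2(1-\delta)^2\lambda}\cdot\frac{2T}{3}+O(\rho).
\end{align*}
Together with~(\ref{4f}) this yields
$$\int_{S'}e^{-a}W\,dx\leq
(1+o(1))\,\frac{e^{-\varepsilon/2}}{(1-\delta)^2}\cdot\frac{2T}{3}
+O(\lambda).$$
Since $T=\lambda^2$, this contradicts~(\ref{4e}) for large $\rho$.
Proposition~\ref{prop2} is proved.

\section{Lower bounds for the minimum modulus}\label{global}
Let $f$ be a nonconstant entire function. We apply
Proposition~\ref{prop2} to
\begin{equation}\label{5a}
v(z):=\Bigl(1-\frac1\Lambda\Bigr)
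\frac{\log|f(r_*e^{z/\rho})|}{\log M(r_*)}
\end{equation}
for suitable $\rho$ and $r_*$. Clearly $B(0)=1-1/\Lambda$. The mean value
of $\log|f|$ over $|z|=r$ is bounded below for $r\geq1$. Hence~(\ref{3a})
holds provided that $r_*$ and $e^{-\Lambda^2}\log M(r_*)$ exceed a
constant depending only on $f$, and that
\begin{equation}\label{5b}
\log M(r_*e^{x/\rho})\leq\Bigl(1+\frac1\Lambda\Bigr)e^x\log M(r_*)
\quad\text{for }|x|\leq\Lambda^2 .
\end{equation}
For Theorem~\ref{thm1} such radii are given by the existence of P\'olya
peaks; see~\cite{Edr} and~\cite{DS}.

\begin{la}\label{lapeaks}
Suppose that $f$ has lower order at most $\rho$ and order at least $\rho$,
where $0<\rho<\infty$. Then there are $r_j\to\infty$ and
$\varepsilon_j\to0$ such that
$$\log M(tr_j)\leq(1+\varepsilon_j)t^\rho\log M(r_j)\quad\text{for }\
\varepsilon_j<t<1/\varepsilon_j .$$
\end{la}

\begin{proof}[Proof of Theorem~$\ref{thm1}${\rm(b)}]
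We may assume that $\varepsilon\leq1$. For fixed $\rho\geq\rho_0$ and all
large $j$, the function~(\ref{5a}) with $r_*=r_j$ satisfies the hypotheses
of Proposition~\ref{prop2}. With the $x$ found there, the required
inequality holds for $r=r_je^{x/\rho}$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm2}${\rm(b)}]
By Littlewood's theorem we may assume that $f$ has infinite order. We
replace Lemma~\ref{lapeaks} by a growth argument of Borel type. Let
$h:=h_{\varepsilon/2}$, let $y_0$ be a large constant, and put
$\tau:=\int_{y_0}^\infty dy/h(y)<\infty$. Define $Y:(-\infty,\tau)\to\R$ by
$$Y(0)=y_0,\qquad Y'=h(\max\{Y,y_0\}).$$
Then $Y$ is linear on $(-\infty,0]$ and tends to $\infty$ at $\tau$. It is
of class $C^1$ and satisfies~(\ref{2a}) away from $0$, with
$\rho_0=h(y_0)$. So $(Y')^{-1/2}$ has Lipschitz constant $\frac12$. As it
tends to $0$ at $\tau$, we have $\tau-t\geq2Y'(t)^{-1/2}$. Consequently
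the intervals occurring in~(\ref{2b}) lie in the domain of $Y$,
and~(\ref{2b}) holds with $Y$ in place of~$X$.

Put $Z(t):=\log_2M(e^t)$ for $t\geq t_0$, where $t_0$ is large. For
$b>t_0$ the function $Z(t)-Y(t-b)$ attains its maximum over
$[t_0,b+\tau)$ at some point $t_b$. On $[t_0,b]$ this function differs by
a constant from $Z(t)-h(y_0)t$, and the latter is unbounded above on
$[t_0,\infty)$ because $f$ has infinite order. Hence $t_b\to\infty$ as
$b\to\infty$. The maximum is at least $Z(b)-y_0$, so for large $b$ we have
$Z(t_b)\geq\max\{Y(t_b-b),y_0\}$. With $\rho:=Y'(t_b-b)$ and
$r_*:=e^{t_b}$ it follows that
$$h(y_0)\leq\rho\leq h(Z(t_b)).$$
In particular $\Lambda\leq2\log Z(t_b)$, so
$e^{-\Lambda^2}\log M(r_*)\to\infty$ as $b\to\infty$. By the choice of
$t_b$ and by~(\ref{2b}),
$$Z(t_b+x/\rho)\leq Z(t_b)+x+O(\rho^{-1/3})\quad\text{for }|x|\leq\Lambda^2.$$
This gives~(\ref{5b}) if $y_0$ was chosen large enough.

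We apply Proposition~\ref{prop2}, with $1$ in place of $\varepsilon$, and
obtain $r=r_*e^{x/\rho}$ with $|x|\leq\Lambda$ such that
$$\log m(r)>-(\Psi(\rho)+1)\log M(r)$$
and
$$\log_2M(r)\geq Z(t_b)-\Lambda-\lambda\geq\tfrac12Z(t_b).$$
Thus $\rho\leq h(2\log_2M(r))$. As $b\to\infty$ we have $r\to\infty$,
and~(\ref{2e}) gives
$$\Psi(\rho)+1\leq2\Bigl(\log_3M(r)+\log_4M(r)
+\bigl(1+\tfrac\varepsilon2\bigr)\log_6M(r)\Bigr)+O(1).$$
Since $\log_6M(r)\to\infty$, the proof is complete.
\end{proof}

\begin{rem}
Both the construction and the lower bound require $\rho$ to be large. They
do not give the exact value of $C(\rho)$ for an individual finite
$\rho>1$.
\end{rem}

\end{document}
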